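\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\title{The slow bond problem for domino shuffling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the slow bond problem for domino shuffling, a $(2+1)$-dimensional growth model in the anisotropic KPZ class. One column of the interface may grow only at a fraction $r$ of its turns. We prove that on an interface of slope $\rho$ this column grows at rate exactly $\min\{r,j(\rho)\}$, where $j(\rho)$ is the explicit rate of the unperturbed model. So there is a queuing transition at $r_c=j(\rho)<1$, in contrast with TASEP, where $r_c=1$. For $r\geq r_c$ the defect has no macroscopic effect. For $r<r_c$ a frozen facet forms next to it, and the column misses only finitely many of its opportunities to grow. We also obtain the hydrodynamic limit for arbitrary initial profiles. The proof is a continuation argument in the space of slopes, which works because the growth velocity has no interior local extremum.
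\end{abstract}

\section{Introduction}

\paragraph{Background and motivation.}
Suppose that a randomly growing interface is slowed down above a single site. Does the defect change the macroscopic shape, and how fast does the interface grow there? These questions go back to Wolf and Tang~\cite{WT90} and to Janowsky and Lebowitz~\cite{JL92,JL94}. The latter considered the totally asymmetric simple exclusion process (TASEP) with the rate of one bond reduced to $r<1$. The \emph{slow bond problem} asks for the maximal current $J(r)$, and in particular for the critical value $r_c$ below which a queue forms.

In $1+1$ dimensions a good deal is known. Sepp\"al\"ainen~\cite{Sep01} and Bahadoran~\cite{Bah04} obtained hydrodynamic limits in terms of the unknown constant $J(r)$. Basu, Sidoravicius and Sly~\cite{BSS14} proved that $r_c=1$ for TASEP. Sarkar, Sly and Zhang~\cite{SSZ24} showed that the transition is of infinite order, in line with a prediction of~\cite{CLST12}. No formula for $J(r)$ is known, although there is one for a variant with deterministic bulk dynamics~\cite{Sch93}. A positive threshold for the strength of the defect was proven for a randomized polynuclear growth model on the line~\cite{BSV10}.

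In $2+1$ dimensions the Kardar--Parisi--Zhang (KPZ) class splits in two, according to the sign of the determinant of the Hessian of the velocity as a function of the slope~\cite{Wol91}. For the isotropic class, columnar defects have been studied non-rigorously through directed polymers, see e.g.~\cite{TL93}. The anisotropic class contains the solvable dimer dynamics, such as that of Borodin and Ferrari~\cite{BF14} and domino shuffling~\cite{EKLP92,Zha18,CT21}. There the velocity is neither convex nor concave, so the last passage representation used in~\cite{Sep01,BSS14,SSZ24} is not available. To our knowledge, neither $r_c$ nor the growth rate of the defect has been determined for a KPZ growth model in $2+1$ dimensions.

In this paper we determine both for domino shuffling. Two upper bounds on the growth rate of the slow column suggest themselves: the rate $j(\rho)$ without the defect, and the frequency $r$ with which the column is allowed to grow. For TASEP the current lies strictly below both of the corresponding bounds for every $r\in(0,1)$. In Theorem~\ref{thm:rate} we show that for shuffling the smaller of the two is attained. Theorem~\ref{thm:hydro} gives the hydrodynamic limit for general initial data, and Theorem~\ref{thm:queue} describes the queued phase down to the lattice scale. The results are unchanged if the randomness near the column is modified in an arbitrary way.

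Let us describe the method. As usual for monotone dynamics~\cite{BS91,Rez01,Zha18}, limit points of the rescaled height satisfy viscosity inequalities away from the column. We show that this forces the set of planes touching the interface from below at the column to be both open and closed in suitable regions of slopes. If the column lags behind a touching plane, we can therefore tilt the plane, as long as its velocity increases, without losing contact. The velocity has no interior local maximum, so we end up at a frozen slope. There the dynamics is deterministic and the effect of the defect can be computed by hand.

The step which gives openness is a multidimensional version of the critical slope lemma of Imbert and Monneau~\cite{IM17}, and our limit problem is an analogue of their flux-limited problems. For deterministic equations with a convex Hamiltonian, an effective condition at a point defect was derived by Achdou and Le Bris~\cite{AL22}. In the comparison argument we double the time variable before the space variable, as in~\cite{LS17,FIM23}. The only integrable input is the known velocity of the unperturbed model.

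\paragraph{Outline.}
Section~\ref{sec:model} contains the definition of the model and the results. The hydrodynamic limit, Theorem~\ref{thm:hydro}, is proven in Section~\ref{sec:hydro}. Theorems~\ref{thm:rate} and~\ref{thm:queue} are deduced in Section~\ref{sec:flat}. Appendix~\ref{sec:app} matches our description of the dynamics with the usual one in terms of dominoes.

\paragraph{Notations.}
For $x\in\R^2$ we write $\|x\|=\max\{|x_1|,|x_2|\}$, $|x|$ for the Euclidean norm, and $\langle x\rangle=\sqrt{1+|x|^2}$. The unit vectors are $e_1,e_2$. The set of slopes is
\[
\Delta=\{p\in\R^2:|p_1|+|p_2|\leq 2\},
\]
with interior $\Delta^\circ$. The subdifferential $D^-u(t,x)$ is the closed set of all $(\alpha,p)\in\R\times\R^2$ such that
\[
u(s,y)\geq u(t,x)+\alpha(s-t)+p\cdot(y-x)-o(|s-t|+|y-x|).
\]
The superdifferential is $D^+u=-D^-(-u)$. We use the same symbols for functions of $x$ alone.

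\section{Model and main results}\label{sec:model}

\subsection{Domino shuffling as a growth model}

For $t\in\Z$ let $\Lambda_t=\{x\in\Z^2:x_1+x_2\equiv t \bmod 2\}$. The set $\Omega_t$ of height functions at time $t$ consists of all $h:\Lambda_t\to\Z$ with
\begin{equation}\label{eq:Omega}
h(x)\equiv 2x_1+t \pmod 4,\qquad |h(x)-h(y)|\leq 2\|x-y\|.
\end{equation}
It is enough to check the inequality for diagonal neighbors, i.e.\ for $x-y\in\{\pm1\}^2$. For $x\in\Lambda_{t+1}$ set
\begin{equation}
T_-h(x)=\max\{h(x+e_1),h(x-e_1)\}-1,\qquad T_+h(x)=\min\{h(x+e_2),h(x-e_2)\}+1.
\end{equation}
We call $h':\Lambda_{t+1}\to\Z$ an \emph{update} of $h$ if $h'(x)\in\{T_-h(x),T_+h(x)\}$ for every $x$.

\begin{lem}\label{lem:basic}
Let $h\in\Omega_t$ and let $h'$ be an update of $h$. Then $T_-h\leq T_+h\leq T_-h+4$, $h'\in\Omega_{t+1}$, and for all choices of signs
\begin{equation}\label{eq:sandwich}
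h(x\pm e_1)-1\leq h'(x)\leq h(x\pm e_2)+1.
\end{equation}
If $h''$ is an update of $h'$, then $h''(x)-h(x)\in\{-2,2\}$ for all $x\in\Lambda_t$.
\end{lem}

\begin{proof}
Each of $x\pm e_1$ is a diagonal neighbor of each of $x\pm e_2$, so the corresponding heights differ by $2$. This gives $T_-h\leq T_+h\leq T_-h+4$, and hence~\eqref{eq:sandwich}. Both $T_\pm h(x)$ are congruent to $2x_1+t+1$ modulo $4$. If $y=x+(\sigma_1,\sigma_2)$ with $\sigma_i=\pm1$, then by~\eqref{eq:sandwich}
\[
h'(x)\leq h(x+\sigma_2e_2)+1=h(y-\sigma_1e_1)+1\leq h'(y)+2.
\]
Thus $h'\in\Omega_{t+1}$. Using~\eqref{eq:sandwich} twice with opposite signs gives $|h''(x)-h(x)|\leq2$, and this difference is congruent to $2$ modulo $4$.
\end{proof}

Let $\omega(t,x)$, for $t\geq1$ and $x\in\Lambda_t$, be independent fair coins with values in $\{+,-\}$. \emph{Domino shuffling} is the Markov chain
\begin{equation}\label{eq:free}
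h_t(x)=T_{\omega(t,x)}h_{t-1}(x).
\end{equation}
See Appendix~\ref{sec:app} for the dominoes. Each site has a turn at every second time step, at which its height changes by $\pm2$. We say that the site \emph{grows} when the change is $+2$. In other words, $(h_t+t)/4$ is a deposition process in which a column receives at most one brick per turn.

For $p\in\Delta$ and $x\in\Lambda_t$, let $f_t^p(x)$ be the largest integer which is at most $p\cdot x$ and is congruent to $2x_1+t$ modulo $4$. Then $f^p_t\in\Omega_t$. We call $f_0^p$ the \emph{flat initial condition} of slope $p$. For $p\in\R^2$ define
\begin{equation}\label{eq:v}
j(p)=\frac1\pi\arccos\left(\frac{\cos(\pi p_1/2)-\cos(\pi p_2/2)}{2}\right),\qquad v(p)=2j(p)-1.
\end{equation}
The next result is the special case of linear initial profiles in the hydrodynamic limit of Zhang~\cite{Zha18}, see also~\cite{CT21}. We check the normalization in Appendix~\ref{sec:app}.

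\begin{thm}[\cite{Zha18}]\label{thm:known}
Let $p\in\Delta^\circ$ and let $h_t$ evolve by~\eqref{eq:free} from $f^p_0$. Then $h_{2n}(0)/(2n)\to v(p)$ in probability.
\end{thm}

So without defect a site grows at a fraction $j(p)$ of its turns. The function $v$ is continuous with values in $[-1,1]$. On $\Delta$ it is strictly increasing in $|p_1|$ and strictly decreasing in $|p_2|$. On $\partial\Delta$ it equals $|p_1|-1=1-|p_2|$.

\subsection{The model with a slow column}

A \emph{defect of rate} $r\in[0,1]$ consists of two objects:
\begin{itemize}
\item a sequence $\gamma_1,\gamma_2,\ldots\in\{0,1\}$ with $(\gamma_1+\dots+\gamma_n)/n\to r$, which we view as a gate at the origin, open at time $2n$ if $\gamma_n=1$ and closed otherwise;
\item a family of signs $\omega'(t,x)$ which agrees with $\omega(t,x)$ whenever $\|x\|>R(t)$, for some nondecreasing function $R$ with $R(t)/t\to0$.
\end{itemize}
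Both may depend on $\omega$ in any way. The basic example has $\omega'=\omega$ and independent Bernoulli$(r)$ variables $\gamma_n$. Biased coins at finitely many sites give an example with $r=1$.

Given $h_{t-1}$, put $\tilde h_t(x)=T_{\omega'(t,x)}h_{t-1}(x)$. The dynamics with defect is
\begin{equation}\label{eq:defect}
h_t(x)=\begin{cases}\min\{\tilde h_t(x),\,h_{t-2}(0)-2+2\|x\|\}, & \text{if } t=2n \text{ and }\gamma_n=0,\\ \tilde h_t(x), &\text{otherwise.}\end{cases}
\end{equation}
When the gate is closed, $h_t$ is the largest element of $\Omega_t$ below $\tilde h_t$ in which the origin has not grown. At such a time Lemma~\ref{lem:basic} gives
\begin{equation}\label{eq:closed}
h_t(0)=h_{t-2}(0)-2,\qquad \tilde h_t-4\leq h_{t-2}-2\leq h_t\leq\tilde h_t.
\end{equation}
Thus a closed gate rejects the brick arriving at the origin, together with those bricks of the same time step which could not be placed without it.

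Let $G_n$ be the number of times the origin grows in its first $n$ turns, so that
\begin{equation}\label{eq:G}
h_{2n}(0)-h_0(0)=4G_n-2n.
\end{equation}
This is the analogue of the integrated current through the slow bond.

In the three theorems below, ``almost surely'' refers to a single event determined by $\omega$. On this event the statements hold simultaneously for all defects and all initial conditions.

\subsection{Growth rate of the slow column}

Our main result is the following.

\begin{thm}\label{thm:rate}
Consider the flat initial condition of slope $\rho\in\Delta^\circ$ and a defect of rate $r$. Almost surely,
\begin{equation}
\lim_{n\to\infty}\frac{G_n}{n}=\min\{r,j(\rho)\}.
\end{equation}
If $r\geq j(\rho)$, then moreover $h_t(x)=\rho\cdot x+v(\rho)t+o(t)$ uniformly in $\|x\|\leq Kt$, for every $K>0$.
\end{thm}

\begin{rem}
The critical rate is therefore $r_c=j(\rho)\in(0,1)$, and the growth rate has a corner at $r_c$. At $\rho=0$ the characteristic speed $\nabla v$ vanishes, as it does for TASEP at density $1/2$. In this case the growth rate is $\min\{r,1/2\}$.
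\end{rem}

\subsection{Hydrodynamic limit}

Throughout the paper we set
\begin{equation}
a=2r-1.
\end{equation}
Let $u_0:\R^2\to\R$ satisfy $|u_0(x)-u_0(y)|\leq2\|x-y\|$. We call a Lipschitz function $w$ on $[0,\infty)\times\R^2$ \emph{admissible} if
\begin{itemize}
\item[(A1)] $w(0,\cdot)\leq u_0$, and $|w(t,x)-w(t,y)|\leq2\|x-y\|$ for all $t,x,y$;
\item[(A2)] $\alpha\leq v(p)$ whenever $t>0$ and $(\alpha,p)\in D^+w(t,x)$;
\item[(A3)] $w(t,0)-w(s,0)\leq a(t-s)$ for $0\leq s\leq t$.
\end{itemize}
Condition (A2) says that $w$ is a viscosity subsolution of $\partial_tw=v(\nabla w)$. By (A1), every $(\alpha,p)\in D^\pm w(t,x)$ has $p\in\Delta$.

Take initial conditions $h_0^N\in\Omega_0$ and let $h^N_t$ evolve by~\eqref{eq:defect}. Define
\[
u_N(t,x)=N^{-1}h^N_{\lfloor Nt\rfloor}([Nx]),
\]
where $[Nx]$ is a point of $\Lambda_{\lfloor Nt\rfloor}$ closest to $Nx$.

\begin{thm}\label{thm:hydro}
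Consider a defect of rate $r$ and assume that $u_N(0,\cdot)\to u_0$ locally uniformly. Then there is a largest admissible function $u$, and almost surely $u_N\to u$ locally uniformly on $[0,\infty)\times\R^2$.
\end{thm}

\begin{rem}\label{rem:free}
The limit depends on the defect only through $r$. The unperturbed model is a special case with $r=1$; call its limit $\bar u$. Thus no modification of the coins within distance $o(t)$ of a column has any macroscopic effect. A function admissible for some $r$ is also admissible for $r=1$, so $u\leq\bar u$. Equality holds if and only if $\bar u$ satisfies (A3).
\end{rem}

\subsection{The queued phase}

Below the critical rate there are exact statements at the microscopic level.

\begin{thm}\label{thm:queue}
In the setting of Theorem~\ref{thm:rate}, let $r<j(\rho)$, and let $\sigma\in\{\pm1\}$ satisfy $\sigma\rho_1\geq0$. Almost surely the following hold.
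\begin{itemize}
\item[(a)] There is $c>0$ such that for all large $n$,
\[
h_{2n}(x)=h_{2n}(0)+2|x_1|\qquad\text{for all }x\in\Lambda_0\text{ with }|x_2|\leq\sigma x_1\leq cn.
\]
\item[(b)] The sequence $G_n-(\gamma_1+\dots+\gamma_n)$ is eventually constant.
\item[(c)] If also $r<1/2$, then the limit shape satisfies, as $x\to0$,
\[
u(1,x)=2r-1+2\max\big\{|x_1|,\ r|x_1|+(1-r)|x_2|\big\}+o(|x|).
\]
\end{itemize}
\end{thm}

\begin{rem}
For independent Bernoulli$(r)$ gates with $0<r<j(\rho)$, part (b) implies that $(G_n-rn)/\sqrt{r(1-r)n}$ is asymptotically standard Gaussian. For $r\geq j(\rho)$ we only show that the effect of the defect is $o(t)$, and we do not determine its true size. Our method does not decide the slow bond problem in the isotropic class, where the velocity has an interior extremum.
\end{rem}

\section{Hydrodynamic limit: proof of Theorem~\ref{thm:hydro}}\label{sec:hydro}

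\subsection{Flat interfaces}

The rule~\eqref{eq:free} makes sense for arbitrary real functions. Let $S_{s,t}$ be the resulting evolution from time $s$ to time $t$, with the original coins $\omega$. The maps $T_\pm$ are monotone, have range one, and commute with the addition of constants. Hence
\begin{equation}\label{eq:contraction}
S_{s,t}f(x)-S_{s,t}g(x)\leq\max_{y\in\Lambda_s,\ \|y-x\|\leq t-s}\big(f(y)-g(y)\big).
\end{equation}
Let $\ell_p(x)=p\cdot x$ and $X^p_{s,t}(x)=S_{s,t}\ell_p(x)-p\cdot x$.

\begin{lem}\label{lem:flat}
Almost surely, for all $p\in\Delta$,
\begin{equation}\label{eq:uniform}
\lim_{N\to\infty}\frac1N\max_{0\leq s<t\leq N}\ \max_{x\in\Lambda_t,\ \|x\|\leq N}\big|X^p_{s,t}(x)-v(p)(t-s)\big|=0.
\end{equation}
\end{lem}

\begin{proof}
Fix $p\in\Delta^\circ$. By~\eqref{eq:contraction}, $X^p_{s,t}(x)$ is within $4$ of $Y=S_{s,t}f^p_s(x)-p\cdot x$. The law of $X^p_{s,t}(x)$ depends only on $t-s$. Denote its mean by $m_{t-s}$. By~\eqref{eq:sandwich} the increments $m_{k+1}-m_k$ are bounded and $|Y|\leq C(t-s)$. Theorem~\ref{thm:known} then gives $m_k/k\to v(p)$.

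The variable $Y$ is a function of $t-s$ independent layers of coins. By Lemma~\ref{lem:basic} and~\eqref{eq:contraction}, changing one layer changes $Y$ by at most $4$. For $t\leq N$ the bounded differences inequality yields
\[
\Pb\big(|Y-\E Y|>N^{2/3}\big)\leq2\exp(-N^{1/3}/8).
\]
There are $O(N^4)$ triples $(s,t,x)$ in~\eqref{eq:uniform}. By Borel--Cantelli, \eqref{eq:uniform} holds almost surely for all rational $p\in\Delta^\circ$. It extends to all $p\in\Delta$, because $v$ is continuous and $|X^p_{s,t}-X^q_{s,t}|\leq2(t-s)|p-q|$ by~\eqref{eq:contraction}.
\end{proof}

From now on we work on the event of Lemma~\ref{lem:flat}. The rest of the argument is deterministic.

\subsection{Inequalities satisfied by limit points}

By~\eqref{eq:sandwich} and~\eqref{eq:closed}, the dynamics with defect satisfies
\begin{equation}\label{eq:crude}
h_{t-1}(x\pm e_1)-1-4\cdot\mathbf 1\{t\text{ even},\ \gamma_{t/2}=0\}\leq h_t(x)\leq h_{t-1}(x\pm e_2)+1.
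\end{equation}
Together with~\eqref{eq:Omega}, this shows that the $u_N$ are uniformly Lipschitz up to errors $O(1/N)$. So every subsequence has a further subsequence converging locally uniformly. In the rest of this section $u$ denotes such a limit point. It is Lipschitz and satisfies (A1), with $u(0,\cdot)=u_0$. It also satisfies (A3), since $h_{2n}(0)-h_{2n-2}(0)\leq4\gamma_n-2$.

\begin{lem}\label{lem:off}
Let $t>0$ and $x\neq0$.
\begin{itemize}
\item[(a)] If $(\alpha,p)\in D^+u(t,x)$, then $\alpha\leq v(p)$.
\item[(b)] If $(\alpha,p)\in D^-u(t,x)$ and $p\cdot x<2\|x\|$, then $\alpha\geq v(p)$. This applies in particular when $p\in\Delta^\circ$.
\end{itemize}
\end{lem}

\begin{proof}
Let $Q$ be a small compact neighborhood of $(t,x)$ which does not meet the axis $\{x=0\}$. For large $N$ we have $\omega'=\omega$ in $NQ$.

(a) The gate can only lower the height. So for small $\tau>0$ and large $N$,
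\begin{equation}\label{eq:local}
h^N_{\lfloor Nt\rfloor}([Nx])\leq \big(S_{\lfloor N(t-\tau)\rfloor,\lfloor Nt\rfloor}\,h^N_{\lfloor N(t-\tau)\rfloor}\big)([Nx]).
\end{equation}
Apply~\eqref{eq:contraction} with $g=\ell_p$, divide by $N$ and use Lemma~\ref{lem:flat}. We get
\[
u(t,x)\leq p\cdot x+v(p)\tau+\max_{\|y-x\|\leq\tau}\big(u(t-\tau,y)-p\cdot y\big)\leq u(t,x)+(v(p)-\alpha)\tau+o(\tau).
\]
Letting $\tau\to0$ gives $\alpha\leq v(p)$.

(b) We first claim that $u(t,x)<u(t,0)+2\|x\|$. Otherwise, for $\theta\in(0,1)$,
\[
u(t,(1-\theta)x)\leq u(t,0)+2(1-\theta)\|x\|\leq u(t,x)-2\theta\|x\|.
\]
The left side is at least $u(t,x)-\theta\,p\cdot x-o(\theta)$, which contradicts $p\cdot x<2\|x\|$.

By~\eqref{eq:defect} and~\eqref{eq:closed}, $h_s(y)\neq\tilde h_s(y)$ is possible only if $h_s(y)=h_s(0)+2\|y\|$. By the claim this does not occur in $NQ$, provided $Q$ is small and $N$ is large in our subsequence. Hence~\eqref{eq:local} is an equality. The argument of (a), now with $f=\ell_p$ in~\eqref{eq:contraction}, gives $\alpha\geq v(p)$.
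\end{proof}

On the axis we start from much weaker bounds, which ignore the coins.

\begin{lem}\label{lem:on}
Let $t>0$.
\begin{itemize}
\item[(a)] If $(\alpha,p)\in D^+u(t,0)$, then $\alpha\leq1-|p_2|$.
\item[(b)] If $(\alpha,p)\in D^-u(t,0)$, then $\alpha\geq a+|p_1|-2$.
\end{itemize}
\end{lem}

\begin{proof}
Between times $N(t-\tau)$ and $Nt$ the gate is closed $(1-r)N\tau/2+o(N)$ times. Iterating~\eqref{eq:crude} with a fixed sign, and using $2(1-r)=1-a$, we get
\[
u(t-\tau,\pm\tau e_1)-(2-a)\tau\leq u(t,0)\leq u(t-\tau,\pm\tau e_2)+\tau.
\]
Both claims follow as $\tau\to0$.
\end{proof}

\subsection{Continuation in the slope}

The bounds of Lemma~\ref{lem:on} are useful at the corners of $\Delta$. The next lemma lets us move a given slope there.

\begin{lem}\label{lem:cont}
Let $w$ be Lipschitz near $(t_0,0)$ and let $(\alpha,p)\in D^-w(t_0,0)$. Let $\delta>0$ and let $O\subset\R^2$ be a connected open set containing $p$. Assume that
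\[
D^-w(t,x)\cap\big((\alpha-\delta,\alpha+\delta)\times O\big)=\emptyset
\]
for all $(t,x)$ near $(t_0,0)$ with $x\neq0$. Then $\{\alpha\}\times O\subset D^-w(t_0,0)$. The same statement holds with $D^+$ in place of $D^-$.
\end{lem}

\begin{proof}
The statement for $D^+$ follows by considering $-w$. We first eliminate the time variable. Near $(t_0,0)$ we have
\[
w(t,x)\geq w(t_0,0)+\alpha(t-t_0)+p\cdot x-E(|t-t_0|)-E(|x|)
\]
for some $E(s)=o(s)$. Enlarging $E$, we may assume that it is $C^1$ with $E(0)=E'(0)=0$. Let
\[
\psi(t)=\alpha(t-t_0)-E(|t-t_0|)-(t-t_0)^2.
\]
Choose a small closed interval $I$ centered at $t_0$ on which $|\psi'-\alpha|<\delta$, and for small $x$ set
\[
f(x)=\min_{t\in I}\big(w(t,x)-\psi(t)\big).
\]
Then $f$ is Lipschitz and $p\in D^-f(0)$. For $x=0$ the minimum is attained only at $t_0$. So for small $x$ it is attained at an interior point $t_x$ of $I$. Since $w(t,y)\geq\psi(t)+f(y)$ with equality at $(t_x,x)$,
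\[
q\in D^-f(x)\quad\Longrightarrow\quad(\psi'(t_x),q)\in D^-w(t_x,x).
\]
Hence $D^-f(x)\cap O=\emptyset$ for small $x\neq0$, and it is enough to prove that $O\subset D^-f(0)$.

The set $O\cap D^-f(0)$ is nonempty and closed in $O$. We show that it is open. Let $q$ belong to it and put $g(x)=f(x)-f(0)-q\cdot x$. Then
\[
\lambda=\liminf_{x\to0}g(x)/|x|\geq0.
\]
If $\lambda>0$, the ball of radius $\lambda$ around $q$ lies in $D^-f(0)$, as required.

Suppose that $\lambda=0$. Choose $b>0$ such that the closed ball of radius $b$ around $q$ lies in $O$. There are arbitrarily small $y\neq0$ such that $g(y)\leq b|y|/16$ and $g\geq-b|y|/16$ on the ball $B=\{x:|x-y|\leq|y|/2\}$. The function
\[
x\mapsto g(x)+b|x-y|^2/|y|
\]
is at most $b|y|/16$ at $y$ and at least $3b|y|/16$ on $\partial B$. So its minimum over $B$ is attained at an interior point $x$, and $x\neq0$. Then $q-2b(x-y)/|y|$ belongs to $D^-f(x)\cap O$, a contradiction.

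Since $O$ is connected, $O\subset D^-f(0)$.
\end{proof}

We now use the shape of $v$.

\begin{prop}\label{prop:axis}
Let $t>0$.
\begin{itemize}
\item[(a)] If $(\alpha,p)\in D^+u(t,0)$, then $\alpha\leq v(p)$. Consequently $u$ is admissible.
\item[(b)] Let $(\alpha,p)\in D^-u(t,0)$ with $p\in\Delta^\circ$ and $\alpha<v(p)$. For $0<\delta<v(p)-\alpha$, let $O_\delta$ be the connected component of $p$ in $\{q\in\Delta^\circ:v(q)>\alpha+\delta\}$. Then
\[
\{\alpha\}\times\overline{O_\delta}\subset D^-u(t,0),
\]
and $\overline{O_\delta}$ contains $2\sigma e_1$ whenever $\sigma\in\{\pm1\}$ and $\sigma p_1\geq0$. Moreover $\alpha\geq a$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Suppose that $v(p)<\alpha-\delta$ for some $\delta>0$. Let $O$ be the component of $p$ in $\{q\in\R^2:v(q)<\alpha-\delta\}$. By Lemmas~\ref{lem:off}(a) and~\ref{lem:cont}, $\{\alpha\}\times O\subset D^+u(t,0)$. Move horizontally from $p$ to $(0,p_2)$, and then vertically away from the origin to one of the points $(0,\pm2)$. Along this path $v$ does not increase, so the endpoint is in $O$. Lemma~\ref{lem:on}(a) gives $\alpha\leq-1\leq v(p)$, a contradiction. Together with Lemma~\ref{lem:off}(a), this proves (A2) for $u$.

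(b) The inclusion follows from Lemmas~\ref{lem:off}(b) and~\ref{lem:cont}, because $D^-u(t,0)$ is closed. Move vertically from $p$ to $(p_1,0)$, and then horizontally to $2\sigma e_1$. Except for its endpoint this path stays in $\Delta^\circ$, and $v$ does not decrease along it. Thus $2\sigma e_1\in\overline{O_\delta}$. Applying Lemma~\ref{lem:on}(b) to $(\alpha,2\sigma e_1)$ gives $\alpha\geq a$.
\end{proof}

\subsection{Comparison}

\begin{prop}\label{prop:comp}
Every admissible function $w$ satisfies $w\leq u$.
\end{prop}

\begin{proof}
Suppose that $w(t_0,x_0)-u(t_0,x_0)=3m>0$. Fix $T>t_0$ and $0<\eta<m(T-t_0)$. Choose $\theta\in(0,1)$ so close to $1$ that, with $\kappa=3(1-\theta)$,
\[
\theta w(t_0,x_0)-u(t_0,x_0)-\kappa\langle x_0\rangle>2m,\qquad(1-\theta)|u_0(0)|<m/2,
\]
and
\begin{equation}\label{eq:theta}
\theta a<a+\frac{\eta}{T^2},\qquad\theta v(q)<v(\theta q-z)+\frac{\eta}{T^2}\quad\text{for all }q\in\Delta,\ |z|\leq\kappa.
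\end{equation}
For $\nu,\e>0$, $t\geq0$, $0\leq s<T$ and $x,y\in\R^2$, consider
\[
\Phi(t,s,x,y)=\theta w(t,x)-u(s,y)-\frac{(t-s)^2}{2\nu}-\frac{|x-y|^2}{2\e}-\kappa\langle y\rangle-\frac{\eta}{T-s}.
\]
Below, $C$ depends only on the Lipschitz constants of $u$ and $w$. Since $w(0,\cdot)\leq u_0=u(0,\cdot)$,
\begin{equation}\label{eq:growth}
\theta w(t,x)-u(s,y)\leq(1-\theta)\big(|u_0(0)|+2|y|\big)+C(t+s+|x-y|).
\end{equation}
So $\Phi$ attains its maximum, and this maximum exceeds $m$. Let $(t,s,x,y)$ be a maximizer. The Lipschitz property of $w$ gives $|t-s|\leq C\nu$ and $|x-y|\leq C\e$, while~\eqref{eq:growth} gives $C(t+s+|x-y|)\geq m/2$. We can therefore fix $\nu$ so small that $t$ and $s$ are bounded away from $0$ for all small $\e$.

Put $\alpha=(t-s)/\nu$, $p=(x-y)/\e$ and $z=\kappa y/\langle y\rangle$. Then $\theta^{-1}(\alpha,p)\in D^+w(t,x)$. By (A1) and (A2), $p=\theta q$ with $q\in\Delta$, and $\alpha\leq\theta v(q)$. Also,
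\[
(\beta,p-z)\in D^-u(s,y),\qquad\text{where }\beta=\alpha-\frac{\eta}{(T-s)^2}.
\]
By~\eqref{eq:theta} we have $\beta<v(p-z)$.

If $y\neq0$, then $(p-z)\cdot y\leq2\theta\|y\|<2\|y\|$, which contradicts Lemma~\ref{lem:off}(b). Hence $y=0$ and $z=0$. Since $p\in\Delta^\circ$, Proposition~\ref{prop:axis}(b) gives $\beta\geq a$. Thus
\begin{equation}\label{eq:alpha}
\alpha\geq a+\eta/T^2\qquad\text{for all small }\e.
\end{equation}

Now let $\e\to0$ along a sequence for which $(t,s,x)\to(\bar t,\bar s,0)$. Then $\bar t>0$, and $\bar t$ maximizes
\[
t'\mapsto\theta w(t',0)-\frac{(t'-\bar s)^2}{2\nu}.
\]
Comparing with $t'\uparrow\bar t$ and using (A3), we get $(\bar t-\bar s)/\nu\leq\theta a$. This contradicts~\eqref{eq:theta} and~\eqref{eq:alpha}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hydro}]
By Propositions~\ref{prop:axis}(a) and~\ref{prop:comp}, every limit point of $u_N$ is admissible and dominates all admissible functions. So the largest admissible function exists and is the only limit point.
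\end{proof}

\section{Flat initial data: proofs of Theorems~\ref{thm:rate} and~\ref{thm:queue}}\label{sec:flat}

In this section $h^N_0=f_0^\rho$ for all $N$, so that $u_0(x)=\rho\cdot x$, and $u$ is the limit given by Theorem~\ref{thm:hydro}. The class of admissible functions is invariant under $w\mapsto\lambda^{-1}w(\lambda\,\cdot,\lambda\,\cdot)$. Therefore
\begin{equation}\label{eq:scale}
u(\lambda t,\lambda x)=\lambda u(t,x),\qquad\lambda>0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
The function $\rho\cdot x+\min\{a,v(\rho)\}\,t$ is admissible. By Lemma~\ref{lem:flat}, the limit without defect is $\bar u(t,x)=\rho\cdot x+v(\rho)t$. Using Remark~\ref{rem:free}, we get
\begin{equation}\label{eq:two}
\rho\cdot x+\min\{a,v(\rho)\}\,t\leq u(t,x)\leq\rho\cdot x+v(\rho)t.
\end{equation}
Also $u(t,0)\leq at$ by (A3), so $u(1,0)=\min\{a,v(\rho)\}$. By~\eqref{eq:G},
\[
\frac{G_n}{n}\to\frac{1+u(1,0)}{2}=\min\{r,j(\rho)\}.
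\]
If $r\geq j(\rho)$, the two bounds in~\eqref{eq:two} coincide, which gives the second claim.
\end{proof}

For Theorem~\ref{thm:queue} we measure how far the interface is from having maximal slope along a half-axis. For $k\geq0$ let
\[
d_n(k)=\tfrac14\big(h_{2n}(0)+4k-h_{2n}(2k\sigma e_1)\big)\geq0.
\]
The next lemma says that this deficit travels towards the origin, and that each closed gate removes one unit of it.

\begin{lem}\label{lem:deficit}
For all $n,k\geq0$ we have $d_{n+1}(k)\leq\big(d_n(k+1)-(1-\gamma_{n+1})\big)^+$.
\end{lem}

\begin{proof}
Using~\eqref{eq:sandwich} twice,
\begin{equation}\label{eq:transport}
\tilde h_{2n+2}(2k\sigma e_1)\geq h_{2n}(2(k+1)\sigma e_1)-2=h_{2n}(0)+4k+2-4d_n(k+1).
\end{equation}
If $\gamma_{n+1}=1$, then $h_{2n+2}=\tilde h_{2n+2}$ and $h_{2n+2}(0)\leq h_{2n}(0)+2$, so $d_{n+1}(k)\leq d_n(k+1)$. If $\gamma_{n+1}=0$, then by~\eqref{eq:defect} and~\eqref{eq:closed},
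\[
4d_{n+1}(k)=\big(h_{2n}(0)-2+4k-\tilde h_{2n+2}(2k\sigma e_1)\big)^+\leq\big(4d_n(k+1)-4\big)^+.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:queue}]
Here $a<v(\rho)$, and the lower bound in~\eqref{eq:two} is attained on the axis. Hence $(a,\rho)\in D^-u(1,0)$. Proposition~\ref{prop:axis}(b) gives
\begin{equation}\label{eq:sub}
\{a\}\times\overline{O_\delta}\subset D^-u(1,0)\qquad\text{for }0<\delta<v(\rho)-a.
\end{equation}
In particular $(a,2\sigma e_1)\in D^-u(1,0)$. Together with (A1) this yields
\[
\phi(\tau):=a+2\tau-u(1,\tau\sigma e_1)=o(\tau)\qquad\text{as }\tau\downarrow0.
\]

(a) Let $c\in(0,1)$ and $m=\lfloor cn\rfloor$. Iterating Lemma~\ref{lem:deficit},
\[
d_n(m)\leq\Big(d_{n-m}(2m)-\sum_{i=n-m+1}^n(1-\gamma_i)\Big)^+.
\]
By Theorem~\ref{thm:hydro} and~\eqref{eq:scale}, as $n\to\infty$,
\[
\frac{d_{n-m}(2m)}{n}\to\frac{1-c}{2}\,\phi\Big(\frac{2c}{1-c}\Big),\qquad\frac1n\sum_{i=n-m+1}^n(1-\gamma_i)\to(1-r)c.
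\]
Since $r<1$ and $\phi(\tau)=o(\tau)$, we can fix $c$ so small that the first limit is less than the second. Then for all large $n$ we have $d_n(m)=0$, that is, $h_{2n}(2m\sigma e_1)=h_{2n}(0)+4m$.

If $|x_2|\leq\sigma x_1\leq m$, then $\|x\|=|x_1|$ and $\|2m\sigma e_1-x\|=2m-|x_1|$. The two corresponding inequalities in~\eqref{eq:Omega} force $h_{2n}(x)=h_{2n}(0)+2|x_1|$.

(b) By (a), $d_n(1)=0$ for all large $n$. Then~\eqref{eq:transport} with $k=0$ gives $\tilde h_{2n+2}(0)\geq h_{2n}(0)+2$. So the origin grows at turn $n+1$ exactly when $\gamma_{n+1}=1$.

(c) Now $a<0$. Let $P=\{q\in\Delta:|q_2|\leq1-a\}$. This is the convex hull of the points $(\pm2,0)$ and $(\pm(1+a),\pm(1-a))$. Its support function is
\[
s_P(x)=\max_{q\in P}q\cdot x=2\max\{|x_1|,\ r|x_1|+(1-r)|x_2|\}.
\]
Writing $U=u(1,\cdot)$, we have to show that $U(x)=a+s_P(x)+o(|x|)$.

For the lower bound, take $\delta$ so small that also $a+\delta<0$. The set $\{q\in\Delta^\circ:v(q)>a+\delta\}$ contains the segment $(-2,2)\times\{0\}$, on which $v\geq0$. Each of its points is joined to this segment by a vertical path inside the set. So the set is connected and equals $O_\delta$. We have $v=a$ at the points $(\pm(1+a),\pm(1-a))$, and $v$ is strictly decreasing in $|q_2|$. Hence these points, as well as $(\pm2,0)$, lie in the closure of $\bigcup_\delta O_\delta$. Since $D^-u(1,0)$ is closed, \eqref{eq:sub} gives $U(x)\geq a+s_P(x)-o(|x|)$.

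For the upper bound, let $U$ be differentiable at $x$. By~\eqref{eq:scale}, $u$ is differentiable at $(1,x)$, with time derivative $U(x)-x\cdot\nabla U(x)=a+O(|x|)$. The monotonicity and boundary values of $v$ give $v(q)\leq1-|q_2|$ on $\Delta$. So (A2) implies $|\partial_2U(x)|\leq1-a+O(|x|)$. Thus for almost every $x$ the gradient $\nabla U(x)$ is within distance $O(|x|)$ of $P$. It follows that $U(x)\leq a+s_P(x)+O(|x|^2)$.
\end{proof}

\appendix

\section{On domino tilings and the velocity}\label{sec:app}

Let $h_t$ be an update of $h_{t-1}\in\Omega_{t-1}$. Together they define a function on $\Z^2$. By Lemma~\ref{lem:basic}, for $y\in\Lambda_t$,
\[
h_t(y)-h_{t-1}(y\pm e_1)\in\{-1,3\},\qquad h_t(y)-h_{t-1}(y\pm e_2)\in\{1,-3\}.
\]
So this is the height function of a domino tiling~\cite{Thu90}. An edge of $\Z^2$ is interior to a domino exactly when the increment along it has modulus $3$.

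The next step of~\eqref{eq:free} replaces the value $c=h_{t-1}(x)$ at each $x\in\Lambda_{t-1}$. Consider the $2\times2$ block centered at $x$.
\begin{itemize}
\item If it contains no domino, then $h_t(x\pm e_1)=c-1$ and $h_t(x\pm e_2)=c+1$, so $T_\pm h_t(x)=c\pm2$. The coin creates two vertical or two horizontal dominoes.
\item If it contains one or two horizontal dominoes, then $T_+h_t(x)=T_-h_t(x)=c-2$. A single domino slides to the other half of the block, and a pair is deleted.
\item The same holds for vertical dominoes, with $T_+h_t(x)=T_-h_t(x)=c+2$.
\end{itemize}
These are the creation, sliding and deletion moves of the shuffling algorithm~\cite{EKLP92}.

To check the normalization in~\eqref{eq:v}, we recall where Theorem~\ref{thm:known} comes from. For $p\in\Delta^\circ$ there is an ergodic Gibbs measure on tilings with slope $p$~\cite{KOS06}. Shuffling preserves it, up to a translation by one lattice step~\cite{Zha18,CT21}. Under this measure, let $a_\pm$ be the probability that the edge $\{y,y\pm e_1\}$ is interior to a domino, and let $b_\pm$ be the same for $\{y,y\pm e_2\}$. These four probabilities satisfy~\cite{CKP01}
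\[
\sin(\pi a_+)\sin(\pi a_-)=\sin(\pi b_+)\sin(\pi b_-).
\]
In the stationary process with $h_0(0)=0$ we have $\E h_t(y)=p\cdot y+vt$ for some constant $v$. Taking expectations of the increments above,
\[
v\mp p_1=-1+4a_\pm,\qquad v\mp p_2=1-4b_\pm.
\]
Substituting into the sine relation gives $2\sin(\pi v/2)=\cos(\pi p_2/2)-\cos(\pi p_1/2)$, which is~\eqref{eq:v}. By ergodicity and the Lipschitz bound, the stationary initial condition differs from $f^p_0$ by $o(t)$ on $\{\|x\|\leq t\}$. By~\eqref{eq:contraction}, both therefore have the same mean velocity. The concentration bound in the proof of Lemma~\ref{lem:flat} turns this into convergence in probability.

\end{document}
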